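\documentclass{amsart}
\usepackage{amsfonts,amssymb,amsmath}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{question}[equation]{Question}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand\C{\mathbb C}
\newcommand\Q{\mathbb Q}
\newcommand\Z{\mathbb Z}
\newcommand\Qbar{\overline{\mathbb Q}}
\newcommand\LL{\mathbb L}
\newcommand\X{\mathcal X}
\newcommand\Y{\mathcal Y}
\newcommand\HH{\mathcal H}
\newcommand\CH{\operatorname{CH}}
\newcommand\AJ{\operatorname{AJ}}
\newcommand\End{\operatorname{End}}
\newcommand\Zalg{\mathcal Z_{\mathrm{alg}}}
\newcommand\Zrat{\mathcal Z_{\mathrm{rat}}}

\begin{document}
\title{Zero loci of cycles modulo algebraic and rational equivalence}
\author{Claude}
\date{Autonomous unpublished manuscript}

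\begin{abstract}
The locus where the Abel--Jacobi class of a family of algebraic cycles vanishes is known to be an algebraic subvariety of the base. We show that the corresponding statement for algebraic equivalence is false. It fails for one-cycles on threefolds and, even modulo torsion, for one-cycles on fourfolds. For rational equivalence, we show that zero loci realize the set of rational points of every affine variety over $\Q$. We also give a family of curves for which a coniveau condition on the powers of the fiber holds exactly when the parameter is an algebraic integer.
\end{abstract}

\maketitle

\section{Introduction}

Let $\X\to S$ be a smooth projective morphism of smooth complex varieties with connected fibers. Let $Z\in\CH^p(\X)$ be a cycle whose restrictions $Z_s$ to the fibers are homologically trivial. Each equivalence relation on cycles determines a zero locus in $S$. We write $\Zrat$, $\Zalg$ and $\mathcal Z_{\AJ}$ for the sets of points where $Z_s$ is rationally trivial, algebraically trivial, or in the kernel of the Abel--Jacobi map.

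The set $\mathcal Z_{\AJ}$ is the zero locus of an admissible normal function. Green and Griffiths conjectured that it is algebraic, in connection with the conjectural filtration on Chow groups. Brosnan and Pearlstein proved this for normal functions with torsion singularities~\cite{BP}. The general case is due to the same authors~\cite{BP2} and to Schnell~\cite{Schnell}. For the other two loci, the theory of Chow varieties gives only a countable union of subvarieties. Mumford's theorem~\cite{Mumford} gives reason to expect nothing better for rational equivalence. Cycles modulo algebraic equivalence form a countable group, however, and one may ask:

\begin{question}\label{question:main}
Is $\Zalg$ an algebraic subvariety of $S$?
\end{question}

For divisors and zero-cycles the answer is yes, since algebraic equivalence is then a topological condition. We show that in general the answer is no, and that passing to rational coefficients does not help.

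For a polynomial $F$ with simple roots, let $C_F$ be the smooth projective curve $y^2=F(x)$. Let $f,g,h$ be monic cubics with nine distinct roots, and put
$$
X=C_f\times C_{fg}\times C_{gh}\times C_h .
$$
Let $W\subset X$ be the image of the curve $y_f^2=f(x)$, $y_g^2=g(x)$, $y_h^2=h(x)$ under the map with $y$-coordinates $(y_f,\,y_fy_g,\,y_gy_h,\,y_h)$. Let $\iota$ be the hyperelliptic involution of the first factor, and put $Z=W-\iota W$.

\begin{theorem}\label{theorem:main-1}
The cycle $Z$ is homologically trivial.
\begin{itemize}
\item[(a)] If the nine roots are algebraically independent over $\Q$, then $Z$ has infinite order modulo algebraic equivalence.
\item[(b)] If $C_f$, $C_g$ and $C_h$ are isogenous and have complex multiplication, then a nonzero multiple of $Z$ is algebraically trivial.
\end{itemize}
The triples $(f,g,h)$ in {\rm(b)} are dense in the classical topology.
\end{theorem}

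With integral coefficients there is an example in the lowest possible dimension.

\begin{theorem}\label{theorem:main-2}
There are a smooth connected curve $T$ over $\Qbar$, a family $\X\to T$ of products of three elliptic curves, and a cycle $Z\in\CH^2(\X)$ such that $\Zalg$ is contained in $T(\Qbar)$ and is dense in $T(\C)$ in the classical topology.
\end{theorem}

\begin{corollary}\label{corollary:range}
Let $1\leq p\leq n$. Question~\ref{question:main} has a positive answer for all families of codimension $p$ cycles on $n$-folds if and only if $p=1$ or $p=n$. With rational coefficients, the answer is negative whenever $3\leq p\leq n-1$.
\end{corollary}

Part (a) of Theorem~\ref{theorem:main-1} is proved by computing a second order infinitesimal invariant. Part (b) follows from the splitting of the motive of a CM elliptic curve. The cycle in Theorem~\ref{theorem:main-2} has order two, and it comes from an identity between symbols. Fix $m\geq2$. For $s\in\C-\{0,1\}$, let $K_s$ be the smooth projective curve
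\begin{equation}\label{eq:kummer}
y^m=1-u,\qquad z^m=1-s/u .
\end{equation}
The divisor of $u$ on $K_s$ is divisible by $m$, so $u$ defines a class $\chi_s\in H^1(K_s,\Z/m)$.

\begin{lemma}\label{lemma:main}
If $s_1+\dots+s_n=1$, then $\chi_{s_1}\times\dots\times\chi_{s_n}$ vanishes on a nonempty Zariski open subset of $K_{s_1}\times\dots\times K_{s_n}$.
\end{lemma}

The proof of the lemma handles products of parameters as well as sums. This leads to a locus of a purely arithmetic nature.

\begin{theorem}\label{theorem:main-3}
Let $m=6$ and $t\in\C-\{0,1\}$. Then $t$ is an algebraic integer if and only if, for some $n\geq1$, the class $\chi_{1/t}^{\times n}\in H^n(K_{1/t}^n,\Z/6)$ vanishes on a nonempty Zariski open set.
\end{theorem}

Finally, we show that zero loci for rational equivalence are as complicated as arbitrary Diophantine equations.

\begin{theorem}\label{theorem:main-4}
Let $E$ be an elliptic curve over $\Q$ without complex multiplication, and let $V$ be an affine variety over $\Q$. Then there are powers $S$ and $X$ of $E_\C$, and a family of zero-cycles $Z_s$ on $X$ parametrized by $S$, such that $\mathcal Z_{\AJ}=S$, the set $\Zrat$ is stable under translation by torsion points, and there is a bijection
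$$
\Zrat/S_{\mathrm{tors}}\cong V(\Q).
$$
It is the restriction of an injective linear map $\Q^n\to S(\C)\otimes\Q$, for a suitable embedding $V\subset\mathbb A^n_\Q$.
\end{theorem}

The family is defined over the function field $\Q(E^2)$, and is computed explicitly from the equations of $V$. In a recent preprint, Bhargava and Burungale prove that a subset of $\Q^r$ is Diophantine if and only if it is recursively enumerable~\cite{BB}. Their theorem, which we use nowhere else, gives:

\begin{corollary}
Every recursively enumerable subset of $\Q^r$ is a coordinate projection of a set $\Zrat/S_{\mathrm{tors}}$ as above. No algorithm decides whether a family of zero-cycles on a complex abelian variety has a rationally trivial member.
\end{corollary}

\begin{remark}
We know of no earlier counterexample to Question~\ref{question:main}. The method of Theorem~\ref{theorem:main-1}(a) goes back to Nori~\cite{Nori}, and infinitesimal invariants modulo algebraic equivalence were developed by Ikeda~\cite{Ikeda} and Voisin~\cite{Voisin}. Torsion in Griffiths groups was constructed by Schoen~\cite{Schoen}. The nonvanishing half of Theorem~\ref{theorem:main-3} is a version of Gabber's argument in the appendix to~\cite{CT}. The new half is the vanishing, and its proof is related to the detection of valuations by rigid elements~\cite{AEJ}.
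\end{remark}

\begin{remark}
These results are consistent with the Bloch--Beilinson conjectures, and prove no case of them. We leave Question~\ref{question:main} open for codimension two cycles with rational coefficients.
\end{remark}

\section{Preliminary Results}

\subsection{Infinitesimal invariants}

We recall the standard construction (cf.~\cite{Ikeda,Voisin}). Let $B$ be a smooth affine variety. Let $\pi:\X\to B$ be a fiber product of smooth projective families of curves, each with a section. Put $\HH^{i,j}=R^j\pi_*\Omega^i_{\X/B}$. A tangent vector $t$ of $B$ acts by the Kodaira--Spencer map
$$
\theta_t:\HH^{i,j}\to\HH^{i-1,j+1}.
$$
These operators commute, and act as derivations on K\"unneth products.

The filtration $L^r\Omega^p_\X=\pi^*\Omega^r_B\wedge\Omega^{p-r}_\X$ gives a spectral sequence converging to $H^q(\X,\Omega^p_\X)$. Its $E_1$-terms are $\Gamma(B,\Omega^r_B\otimes\HH^{p-r,q})$, and $d_1=\theta$. It is compatible with pullbacks, cup products and integration along a factor of $\X$, hence with relative correspondences. It degenerates at $E_2$, because $d_k$ changes the degree of the fiber cohomology by $1-k$ and commutes with the relative K\"unneth projectors.

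Suppose that the class of $Z\in\CH^p(\X)$ lies in $L^rH^p(\X,\Omega^p_\X)$. It then has an invariant $\delta Z$ in the middle cohomology of
$$
\Omega^{r-1}_B\otimes\HH^{p-r+1,p-1}\to\Omega^r_B\otimes\HH^{p-r,p}\to\Omega^{r+1}_B\otimes\HH^{p-r-1,p+1}.
$$
A cycle which is homologically trivial on the fibers has its class in $L^1$. The composite of correspondences with classes in $L^r$ and $L^{r'}$ has its class in $L^{r+r'}$. Up to sign, its invariant is the product of the two invariants, contracted along the common factor.

Using Serre duality, we write a cochain at a point of $B$ as a multilinear form $\phi(e;t_1,\dots,t_r)$. Here the $t_i$ are tangent vectors, and $e$ is a class of complementary type on the fiber. If $\theta_{t_i}e=0$ for all $i$, this number depends only on the cohomology class of $\phi$. For $r=1$, the cocycle condition is $\phi(\theta_tn;v)=\phi(\theta_vn;t)$. In particular,
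\begin{equation}\label{eq:cocycle}
\theta_vn=0\quad\Longrightarrow\quad\phi(\theta_tn;v)=0\ \text{ for all }t.
\end{equation}

Now let $\X$ have relative dimension four. For a tangent vector $v$ at $b\in B$, put
$$
A(v)=\operatorname{span}\{\,\theta_tn\mid t\in T_bB,\ n\in H^{4,0}(X_b),\ \theta_vn=0\,\}\subseteq H^{3,1}(X_b).
$$
Note that $\theta_vA(v)=0$.

\begin{lemma}\label{lemma:criterion}
Let $\Y\to B$ be a smooth projective family of curves with a section. Let $a\in\CH^1(\Y)$ and $\Gamma\in\CH^3(\Y\times_B\X)$ be homologically trivial on the fibers. Then
$$
\delta(\Gamma_*a)(e;v,v')=0\qquad\text{for all }e\in A(v)\cap A(v').
$$
\end{lemma}

\begin{proof}
Choose cocycles representing $\delta a$ and $\delta\Gamma$. At $b$, write $\delta a=\sum\psi_i\otimes\gamma_i$, with $\psi_i\in T_b^*B$ and $\gamma_i\in H^{0,1}(Y_b)$. Put $\phi_i(e;t)=\delta\Gamma(\gamma_i\otimes e;t)$. Then $\delta(\Gamma_*a)$ is represented by $\pm\sum\psi_i\wedge\phi_i$.

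Since $\theta$ kills $H^{0,1}(Y_b)$, we have $\theta_t(\gamma_i\otimes n)=\gamma_i\otimes\theta_tn$. Hence each $\phi_i$ inherits property \eqref{eq:cocycle} from $\delta\Gamma$. It follows that $\phi_i(e;v)=\phi_i(e;v')=0$.
\end{proof}

\subsection{Hyperelliptic curves}

We identify a holomorphic form $\alpha(x)\,dx/y$ on $C_F$ with the polynomial $\alpha$. Let $t$ be the tangent vector which moves each root $r$ of $F$ with velocity $t_r$. With a suitable normalization of the cup product,
\begin{equation}\label{eq:ks}
\langle\theta_t\alpha,\beta\rangle=\sum_{F(r)=0}t_r\,\frac{\alpha(r)\beta(r)}{F'(r)}.
\end{equation}
Indeed, the derivative of $\alpha\,dx/y$ with respect to $r$ is $\alpha\,dx/(2(x-r)y)$. Its only pole lies over $r$. Its product with a local primitive of $\beta\,dx/y$ has residue $2\alpha(r)\beta(r)/F'(r)$ there.

We also use the residue identity
\begin{equation}\label{eq:lagrange}
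\sum_{f(r)=0}\frac{\beta(r)}{f'(r)}=0\qquad(\deg f=3,\ \deg\beta\leq1).
\end{equation}

\subsection{Torsion cycles}

We write $N^1$ for the subgroup of cohomology classes which vanish on a nonempty Zariski open set.

\begin{theorem}[Bloch~\cite{Bloch}, Merkurjev--Suslin~{\cite[\S18]{MS}}]\label{theorem:bms}
Let $X$ be smooth and projective over an algebraically closed subfield of $\C$, and let $\ell$ be a prime. Bloch's map is an isomorphism from the $\ell$-primary torsion of $\CH^2(X)$ onto $N^1H^3(X,\Q_\ell/\Z_\ell(2))$. On homologically trivial cycles it agrees, up to sign, with the Abel--Jacobi map.
\end{theorem}

\subsection{Symbols}

For a field $F\supseteq\C$, let $H^*(F)$ be Galois cohomology with coefficients in $\Z/m\cong\mu_m$. An element $a\in F^*$ has a class $(a)\in H^1(F)$, and the Steinberg relation is $(a)(1-a)=0$. Nonzero constants have trivial class. In particular, $(a)(a)=(a)(-1)=0$.

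For $a,b\in F^*$ and $c\in\C$ with $ca+b\neq0$, we have
\begin{equation}\label{eq:sum}
(ca+b)(b/a)=(a)(b).
\end{equation}
For $c=0$ this is anticommutativity. For $c\neq0$, write $(ca+b)=(a)+(1+b/ca)$. The second term kills $(b/a)=(-b/ca)$.

Applying the Steinberg relation to
$$
\frac{1-b}{1-ab}+\frac{b(1-a)}{1-ab}=1
$$
shows that, when $a,b,ab\neq1$,
\begin{equation}\label{eq:product}
(1-ab)(b)\ \text{ lies in the ideal generated by }(1-a)\text{ and }(1-b).
\end{equation}

\section{Algebraic Equivalence Modulo Torsion}

We now prove Theorem~\ref{theorem:main-1}. Let $B\subset\mathbb A^9$ be the space of ordered roots of $f,g,h$. Its tangent space at any point is $T_f\oplus T_g\oplus T_h$.

Let $C\subset C_f\times C_{fg}\times C_g$ be the curve with $y$-coordinates $(y_f,y_fy_g,y_g)$, and put $z=C-\iota C$. The curve $C$ is stable under an even number of sign changes. Hence each of the three hyperelliptic involutions acts on $z$ by $-1$. Thus $z$ lies on the summand $h^1(C_f)\otimes h^1(C_{fg})\otimes h^1(C_g)$, which has cohomology only in degree three. Since the integral cohomology of a product of curves is torsion-free, $z$ is homologically trivial.

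Define $C'$ and $z'$ on $C_g\times C_{gh}\times C_h$ in the same way. Both $C$ and $C'$ are finite over $C_g$, and $C\times_{C_g}C'$ maps birationally onto $W$. Composition along $C_g$ therefore gives
\begin{equation}\label{eq:composite}
z'\circ z=2Z .
\end{equation}
So $Z$ is homologically trivial, and its class over $B$ lies in $L^2$.

\subsection{The CM fibers}

Suppose that $C_f$, $C_g$ and $C_h$ are isogenous to an elliptic curve $E$ with $\End(E)\otimes\Q=k$ imaginary quadratic. We use Chow motives with coefficients in $k$, and identify the three motives $h^1$ by isogenies. The action of $k$ gives a splitting $h^1(E)=\psi_+\oplus\psi_-$.

Transposition of correspondences induces complex conjugation on $k$. Hence the pairing $h^1(E)\otimes h^1(E)\to\LL$ vanishes on $\psi_+\otimes\psi_+$ and on $\psi_-\otimes\psi_-$, and it exhibits the Lefschetz motive $\LL$ as a summand of $\psi_+\otimes\psi_-$. The complement has no cohomology. It is therefore zero, because motives of curves are finite dimensional~\cite{Kimura}. Thus
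\begin{equation}\label{eq:tate}
\psi_+\otimes\psi_-\cong\LL .
\end{equation}

Decompose $z=z^{++}+z^{+-}+z^{-+}+z^{--}$ according to the two elliptic factors. By \eqref{eq:tate}, the mixed terms belong to
$$
\CH^2(h^1(C_{fg})\otimes\LL)=\operatorname{Pic}^0(C_{fg})\otimes k,
$$
and so are algebraically trivial. The same holds for $z'$. Composition along $C_g$ pairs only opposite signs. Therefore, modulo algebraic equivalence,
$$
2Z\equiv z'^{--}\circ z^{++}+z'^{++}\circ z^{--}.
$$
In both terms, the signs on $C_f$ and $C_h$ are opposite. By \eqref{eq:tate} again, these terms belong to
$$
\CH^3\bigl(h^1(C_{fg})\otimes h^1(C_{gh})\otimes\LL\bigr)=\CH^2\bigl(h^1(C_{fg})\otimes h^1(C_{gh})\bigr).
$$
This group consists of zero-cycles of degree zero on a surface, which are algebraically trivial. This proves (b).

The three $j$-invariants define an open map on $B(\C)$, and an isogeny class is dense in the $j$-line. The density assertion follows.

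\subsection{The infinitesimal invariant}

Fix any point of $B$. Let $\omega_f$ be the form $dx/y$ on $C_f$, and let $\eta_f$ be a generator of $H^{0,1}(C_f)$. We use the same notation for $g$ and $h$. Since the cubics are monic, we can factor
$$
f-g=\alpha\ell,\qquad h-g=\alpha'\ell'
$$
into polynomials of degree at most one. We regard $\alpha,\ell$ as holomorphic forms on $C_{fg}$, and $\alpha',\ell'$ as holomorphic forms on $C_{gh}$.

Let $U\subset T_f$ be the plane of vectors whose velocity $t_r$ is an affine function of $r$. Let $v\in U$ be the vector with $v_r=\ell(r)$. Define $v'\in U'\subset T_h$ in the same way, using $\ell'$. By \eqref{eq:ks} and \eqref{eq:lagrange}, $U$ kills $\omega_f$ and $U'$ kills $\omega_h$.

At a root $r$ of $f$ we have $\alpha(r)\ell(r)=-g(r)$. Hence, for every $\beta\in H^{1,0}(C_{fg})$,
$$
\langle\theta_v\alpha,\beta\rangle=-\sum_{f(r)=0}\frac{\beta(r)}{f'(r)}=0 .
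$$
This calculation and its analogue for $h$ give
\begin{equation}\label{eq:kill}
\theta_v\alpha=0,\qquad\theta_{v'}\alpha'=0 .
\end{equation}
Put
$$
e=\omega_f\otimes\alpha\otimes\alpha'\otimes\eta_h\in H^{3,1}(X).
$$

\begin{lemma}\label{lemma:test}
We have $e\in A(v)\cap A(v')$.
\end{lemma}

\begin{proof}
The classes $\theta_t\gamma$, with $t\in U$ and $\gamma\in H^{1,0}(C_{fg})$, span $H^{0,1}(C_{fg})$. Indeed, products of two affine functions span the quadratic polynomials. So by \eqref{eq:ks}, a form $\beta$ orthogonal to all these classes vanishes at the three roots of $f$, and is zero. In the same way, $\theta_{U'}H^{1,0}(C_{gh})$ spans $H^{0,1}(C_{gh})$.

Let $n=\omega_f\otimes\alpha\otimes\alpha'\otimes\omega_h$. It is killed by $\theta_v$ and $\theta_{v'}$. Choose $t\in T_h$ with $\theta_t\omega_h=\eta_h$.

By \eqref{eq:kill}, $\theta_v$ kills $\omega_f\otimes\alpha\otimes H^{1,0}(C_{gh})\otimes\omega_h$. Applying $U'$, we find
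$$
\omega_f\otimes\alpha\otimes H^{0,1}(C_{gh})\otimes\omega_h\subseteq A(v).
$$
The class $\theta_tn\in A(v)$ differs from $e$ by an element of this subspace. Hence $e\in A(v)$.

Likewise, applying $U$ gives
\begin{equation}\label{eq:subspace}
\omega_f\otimes H^{0,1}(C_{fg})\otimes\alpha'\otimes\omega_h\subseteq A(v').
\end{equation}
The polynomial $\alpha'$ divides $h-g$, so it vanishes at no root of $g$. By \eqref{eq:ks}, the map $T_g\to H^{0,1}(C_{gh})$ which sends $t'$ to $\theta_{t'}\alpha'$ is therefore onto. Choose $t'\in T_g$ with $\theta_{t+t'}\alpha'=0$. Then
$$
\theta_{t+t'}n=\omega_f\otimes\theta_{t'}\alpha\otimes\alpha'\otimes\omega_h+e .
$$
Together with \eqref{eq:subspace}, this shows that $e\in A(v')$.
\end{proof}

\begin{lemma}\label{lemma:nonzero}
We have $\delta Z(e;v,v')\neq0$.
\end{lemma}

\begin{proof}
We first compute one component of $\delta z$. Restrict to the subfamily on which the roots of $f$ move by $r\mapsto\lambda r+\mu$ and the other roots are fixed. After adjoining $\sqrt\lambda$, both $C_f$ and $C_g$ are constant on this subfamily. The coordinate on the constant curve $C_f$ is $(x-\mu)/\lambda$. Thus $\omega_f\wedge\omega_g$ is a $2$-form on the total space. Along the fiber $(\lambda,\mu)=(1,0)$, its restriction to the family of curves $C$ is
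$$
\frac{dx-d\mu-x\,d\lambda}{y_f}\wedge\frac{dx}{y_g}=-(d\mu+x\,d\lambda)\wedge\frac{dx}{y_fy_g}.
$$
Contraction with $v$ gives $-\ell\,dx/(y_fy_g)$. The form $z_*(\omega_f\wedge\omega_g)$ is twice the trace of this $2$-form to the family of curves $C_{fg}$. By compatibility with correspondences, there is a constant $c\neq0$ such that
\begin{equation}\label{eq:two-form}
\delta z(\omega_f\otimes\gamma\otimes\omega_g;v)=c\,\langle\gamma,\ell\rangle,\qquad\gamma\in H^{0,1}(C_{fg}).
\end{equation}

The class $n_0=\omega_f\otimes\alpha\otimes\omega_g$ is killed by $\theta_v$. By \eqref{eq:cocycle}, $\delta z(\theta_tn_0;v)=0$ for all $t$. Let $t$ move a single root $r$ of $fg$ with velocity one. By \eqref{eq:ks} and \eqref{eq:two-form}, the term $\omega_f\otimes\theta_t\alpha\otimes\omega_g$ of $\theta_tn_0$ contributes
$$
c\,\frac{(f-g)(r)}{(fg)'(r)}\neq0 .
$$
There is just one other term. It is a multiple of $\omega_f\otimes\alpha\otimes\eta_g$ if $r$ is a root of $g$, and of $\eta_f\otimes\alpha\otimes\omega_g$ if $r$ is a root of $f$. Consequently,
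\begin{equation}\label{eq:first-invariants}
\delta z(\omega_f\otimes\alpha\otimes\eta_g;v)\neq0,\qquad\delta z(\eta_f\otimes\alpha\otimes\omega_g;v)\neq0 .
\end{equation}

The cycle $z$ does not depend on $h$, and $z'$ does not depend on $f$. We may therefore choose cocycles with $\delta z(\,\cdot\,;v')=0$ and $\delta z'(\,\cdot\,;v)=0$. Now use \eqref{eq:composite} and contract along $H^1(C_g)$. For reasons of type, only one term remains. Up to a nonzero factor, $\delta Z(e;v,v')$ equals
$$
\delta z(\omega_f\otimes\alpha\otimes\eta_g;v)\cdot\delta z'(\omega_g\otimes\alpha'\otimes\eta_h;v').
$$
The first factor is nonzero by \eqref{eq:first-invariants}. The second is nonzero by the second half of \eqref{eq:first-invariants}, with $h$ in place of $f$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:main-1}(a)]
Suppose that $NZ$ is algebraically trivial, with $N\neq0$, at a point with algebraically independent coordinates. Algebraic triviality is unaffected by an extension of algebraically closed fields. So $NZ$ is algebraically trivial on the geometric generic fiber over $\Q$. After replacing $B$ by a nonempty affine variety \'etale over it, we can write $NZ=\Gamma_*a$. Here $\Y\to B$ is a smooth projective family of curves, $a$ is the difference of two sections, and $\Gamma\in\CH^3(\Y\times_B\X)$.

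Compose $\Gamma$ with the projector onto $h^1(\Y)$, and with the product of the four operators $1-\iota_j$ on $\X$, where the $\iota_j$ are the hyperelliptic involutions. After shrinking $B$, the first operation does not change $\Gamma_*a$. The second multiplies it by $16$. The class of the new $\Gamma$ on a fiber has degree six and lies in a tensor product of five groups $H^1$, so it is zero. Lemmas~\ref{lemma:criterion} and~\ref{lemma:test} now give $16N\,\delta Z(e;v,v')=0$. This contradicts Lemma~\ref{lemma:nonzero}.
\end{proof}

\section{Symbols and Torsion Cycles}

\subsection{Sums and products of parameters}

The following definition imitates the relations which hold in the presence of an absolute value with $|s|<|u|<1$.

\begin{definition}
Let $F\supset\C$ be a field, and let $\omega\in H^n(F)$ with $n\geq1$. A number $s\in\C$ is \emph{small} for $\omega$ if there exist $u\in F-\C$ and $\beta\in H^{n-1}(F)$ such that
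$$
(u)\beta=(u-s)\beta=\omega,\qquad(1-u)\beta=0 .
$$
\end{definition}

If $1$ is small for $\omega$, then $\omega=0$. By \eqref{eq:kummer}, $s$ is small for the image of $\chi_s$ in $H^1(\C(K_s))$, with $\beta=1$.

\begin{theorem}\label{theorem:closure}
Let $F_1,F_2\subset F$ be algebraically independent extensions of $\C$. Suppose that $s_i$ is small for $\omega_i\in H^*(F_i)$. Then
$$
s_1+s_2,\qquad 1-(1-s_1)(1-s_2),\qquad s_1s_2
$$
are small for $\omega_1\omega_2\in H^*(F)$.
\end{theorem}

\begin{proof}
Choose $u_i$ and $\beta_i$ as in the definition, and put $u_i'=u_i-s_i$. We write $\equiv$ for congruence modulo the ideal generated by the four classes $(1-u_i)$ and $(u_i'/u_i)$. This ideal kills $\beta_1\beta_2$. For each of the three values of $s$, it therefore suffices to find $u\in F-\C$ and $\gamma\in H^1(F)$ with
\begin{equation}\label{eq:witness}
(u)\gamma\equiv(u-s)\gamma\equiv(u_1)(u_2),\qquad(1-u)\gamma\equiv0 .
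\end{equation}
We then take $\beta=\pm\gamma\beta_1\beta_2$.

For $s=s_1+s_2$, take $u=u_1+u_2$ and $\gamma=(u_2/u_1)\equiv(u_2'/u_1')$. Since $u-s=u_1'+u_2'$, the first two conditions follow from \eqref{eq:sum}. The Steinberg relation gives
$$
(1-u)(u_2)\equiv\Bigl(1-\frac{u_2}{1-u_1}\Bigr)\Bigl(\frac{u_2}{1-u_1}\Bigr)=0 .
$$
By symmetry $(1-u)(u_1)\equiv0$, which proves the last condition.

For the second value of $s$, let $1-u$ be the product of $1-u_1$ and $1-u_2$ in $F$, and keep the same $\gamma$. Then $(1-u)\equiv0$. In $F$ we have
$$
u=u_1+u_2\cdot[1-u_1],\qquad u-s=[1-s_2]\cdot u_1'+u_2'\cdot[1-u_1].
$$
Since $(1-u_1)\equiv0$, the first two conditions again follow from \eqref{eq:sum}.

For $s=s_1s_2$, take $u=u_1u_2$ and $\gamma=(u_2)$. Then $(u)\gamma=(u_1)(u_2)$, and $(1-u)\gamma\equiv0$ by \eqref{eq:product}. If $s=0$ we are done. Otherwise, apply \eqref{eq:product} to $a=s_1/u_1$ and $b=s_2/u_2$. This gives $(1-s/u)\gamma\equiv0$, and hence $(u-s)\gamma\equiv(u)\gamma$.
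\end{proof}

Lemma~\ref{lemma:main} follows at once: by induction, $s_1+\dots+s_n=1$ is small for the restriction of $\chi_{s_1}\times\dots\times\chi_{s_n}$ to the generic point.

\begin{proof}[Proof of Theorem~\ref{theorem:main-3}]
Put $s=1/t$. Let $\Sigma$ be the set of numbers which are small for the generic restriction of $\chi_s^{\times n}$ for some $n$. It contains $s$, and is closed under the three operations of Theorem~\ref{theorem:closure}.

Suppose that $t$ is an algebraic integer. Its monic equation can be rewritten as $P=1+Q$, where $P$ and $Q$ are sums of positive powers of $s$, with repetitions allowed. Adding $s$ to both sides, we may assume that both sums are nonempty. Then $P,Q\in\Sigma$. Hence $\Sigma$ contains $Q^2$ and $1-(1-P)^2=1-Q^2$. It therefore contains their sum $1$, and some $\chi_s^{\times n}$ vanishes at the generic point.

Conversely, suppose that $t$ is not an algebraic integer. There is a valuation $w:\C^*\to\Lambda$ with $w(s)>0$. The group $\Lambda$ is divisible, and the residue field is algebraically closed. Choose $p\in\{2,3\}$ different from the residue characteristic. Extend $w$ to $F=\C(u_1,\dots,u_n)$ by
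$$
w\Bigl(\sum c_Iu^I\Bigr)=\min_I\,(w(c_I),I)\in\Lambda\oplus\Z^n,
$$
with the lexicographic order. Then $0<w(u_i)<w(s)$. Thus $1-u_i$ and $1-s/u_i$ are $p$-th powers in the henselization $F^h$.

The ring $H^*(F^h,\Z/p)$ is the exterior algebra on the value group modulo $p$~\cite{Wadsworth}. So the product $(u_1)\cdots(u_n)$ is nonzero in it. Let $F'\subset\C(K_s^n)$ be obtained from $F$ by adjoining the $p$-th roots of all $1-u_i$ and $1-s/u_i$. The field $F'$ embeds in $F^h$, so the product is nonzero over $F'$. Since $[\C(K_s^n):F']$ is prime to $p$, it remains nonzero over $\C(K_s^n)$. It is the reduction of $\chi_s^{\times n}$ modulo $p$.
\end{proof}

\subsection{One-cycles on threefolds}

We now prove Theorem~\ref{theorem:main-2}. Take $m=2$. Then $K_s$ has genus one, and $\chi_s\neq0$. The function $uyz$ exhibits $K_s$ as a double cover of the Legendre curve $Y^2=u(1-u)(u-s)$. For $s\neq0,1,2$, put
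$$
X_s=K_{-1}\times K_s\times K_{2-s},\qquad\chi=\chi_{-1}\times\chi_s\times\chi_{2-s}\in H^3(X_s,\Z/2).
$$
The class $\chi$ defines a flat $2$-torsion section $\nu$ of the family of intermediate Jacobians. By Lemma~\ref{lemma:main}, it lies in $N^1$.

Choose a transcendental number $s_0$, and apply Theorem~\ref{theorem:bms} over the algebraic closure of $\Q(s_0)$. We obtain a cycle of order two on $X_{s_0}$. It is homologically trivial, because $H^4(X_{s_0},\Z)$ is torsion-free, and its Abel--Jacobi class is $\nu(s_0)$. Spread it out to a cycle $Z$ with $2Z=0$, over a connected curve $T$ which is defined over $\Qbar$ and \'etale over the $s$-line. The normal function of $Z$ is a $2$-torsion section which agrees with $\nu$ at one point. So it equals $\nu$ everywhere. We denote a point of $T$ by its coordinate $s$.

\emph{The zero locus is contained in $T(\Qbar)$.} Let $s$ be transcendental. The $j$-invariant of $K_s$ has a pole at $s=0$, and that of $K_{2-s}$ does not. Both are transcendental, while that of $K_{-1}$ is algebraic. The three curves are therefore pairwise non-isogenous. By~\cite{Imai}, the Hodge group of $X_s$ is the product of the Hodge groups of the factors. Hence
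$$
H=H^1(K_{-1})\otimes H^1(K_s)\otimes H^1(K_{2-s})
$$
is a simple rational Hodge structure, with $H^{3,0}\neq0$. An algebraically trivial cycle has its Abel--Jacobi class in the subtorus attached to a Hodge substructure of type $(2,1)+(1,2)$. Its projection to the intermediate Jacobian of $H$ is therefore zero. The projection of $\nu(s)$ is nonzero, since $\chi$ is a nonzero element of $H_\Z/2$. Thus $Z_s$ is not algebraically trivial.

\emph{The zero locus is dense.} Suppose that there is a divisor $D$ on $K_{-1}\times K_s$ whose class is $\chi_{-1}\times\chi_s$ modulo $2$. Let $\epsilon$ be the $2$-torsion divisor class on $K_{2-s}$ corresponding to $\chi_{2-s}$. Then $D\times\epsilon$ is a torsion cycle with Abel--Jacobi class $\nu(s)$. By the injectivity in Theorem~\ref{theorem:bms}, $Z_s=D\times\epsilon$. This cycle is algebraically trivial.

To find such points, work in a small disk in $T$, with flat symplectic bases. Let $\tau_0$ and $\tau(s)$ be the periods of $K_{-1}$ and $K_s$. Integral classes in $H^1(K_{-1})\otimes H^1(K_s)$ have coordinates $(a,b,c,d)\in\Z^4$ in which the condition to be of type $(1,1)$ is
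$$
a\tau_0+b=\tau(s)\,(c\tau_0+d).
$$
The vectors in a fixed class modulo $2$ have dense image in $\mathbb P^3(\mathbb R)$. So the corresponding numbers $(a\tau_0+b)/(c\tau_0+d)$ are dense in $\C$. The map $\tau$ is holomorphic and nonconstant, hence open. By the Lefschetz $(1,1)$ theorem, $D$ exists for a dense set of $s$. This proves Theorem~\ref{theorem:main-2}.

\begin{proof}[Proof of Corollary~\ref{corollary:range}]
For $p=1$ and $p=n$, algebraic and integral homological equivalence agree. For $2\leq p\leq n-1$, multiply the family of Theorem~\ref{theorem:main-2} by $\mathbb P^{n-3}$, and the cycle by a linear subspace of codimension $p-2$. By the projective bundle formula, this does not change $\Zalg$. For the last assertion, do the same with Theorem~\ref{theorem:main-1} and $\mathbb P^{n-4}$.
\end{proof}

\section{Rational Equivalence}

Let $E$ be as in Theorem~\ref{theorem:main-4}, and let $\omega$ be a nonzero invariant form on it, defined over $\Q$. For $a,b\in E(\C)$, put
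$$
\{a,b\}=([a]-[0])\times([b]-[0])\in\CH_0(E^2_\C).
$$
This cycle lies in the Albanese kernel, and is additive in each variable. Since $E(\C)$ is divisible, the symbol factors through the tensor square of $E(\C)\otimes\Q$.

Let $da\in\Omega^1_{\C/\Qbar}$ be the pullback of $\omega$ by $a:\operatorname{Spec}\C\to E$. It is a closed form. Mumford's invariant~\cite{Mumford} is the homomorphism $\CH_0(E^2_\C)\to\Omega^2_{\C/\Qbar}$ which sends a point $(a,b)$ to $da\wedge db$. It sends $\{a,b\}$ to $da\wedge db$.

Fix a point $(P_1,P_2)\in E^2(\C)$ which is generic over $\Qbar$. Then $dP_1\wedge dP_2\neq0$, so $\{P_1,P_2\}$ has infinite order.

The next lemma is of a kind proved by Rosenschon and Saito~\cite{RS}. We include a direct argument.

\begin{lemma}\label{lemma:constant}
Let $c\in E(\Qbar)$, and let $P\in E(\C)$ be transcendental. If $\{c,P\}$ is torsion, then so is $c$.
\end{lemma}

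\begin{proof}
Let $\wp=\Delta-E\times0-0\times E$. On $E^3$, consider $\zeta=p_1^*([c]-[0])\cdot p_{23}^*\wp$. Its restriction to the generic fiber of $p_3$ becomes $\{c,P\}$ over $\C$, and so is torsion. Hence, in $\CH_1(E^3_{\Qbar})\otimes\Q$, the cycle $\zeta$ is a combination of cycles $D\times[d]$, with $D$ a divisor on $E^2$.

For a one-cycle $\xi$ on $E^3$, let $A_1(\xi)$ and $A_2(\xi)$ be the sums in $E(\Qbar)\otimes\Q$ of the zero-cycles
$$
p_{1*}(\xi\cdot p_{23}^*\wp),\qquad p_{2*}(\xi\cdot p_{13}^*\wp).
$$
For $\xi=D\times[d]$, these are the images of $d$ under the endomorphism induced by $D$ and under its dual. They are equal, because $\End(E_{\Qbar})=\Z$. Thus $A_1(\zeta)=A_2(\zeta)$. On the other hand, $\wp^2=-2$ gives $A_1(\zeta)=-2c$, while $A_2(\zeta)=c$. So $c=0$ in $E(\Qbar)\otimes\Q$.
\end{proof}

\begin{lemma}\label{lemma:rationals}
A point $(a_1,a_2)\in E^2(\C)$ satisfies
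\begin{equation}\label{eq:rationals}
\{a_i,P_j\}=\{P_i,a_j\},\qquad i,j\in\{1,2\},
\end{equation}
if and only if there is $x\in\Q$ such that $a_1=xP_1$ and $a_2=xP_2$ in $E(\C)\otimes\Q$.
\end{lemma}

\begin{proof}
Such points satisfy \eqref{eq:rationals} by bilinearity. Conversely, apply Mumford's invariant to \eqref{eq:rationals}. For $i=j$ we get $da_i\wedge dP_i=0$, so $da_i=x_i\,dP_i$ with $x_i\in\C$. For $i\neq j$ we get $x_1=x_2$. Call this number $x$. The forms $da_i$ and $dP_i$ are closed, so the differential of $x$ in $\Omega^1_{\C/\Qbar}$ is proportional to both $dP_1$ and $dP_2$. It is therefore zero, and $x\in\Qbar$.

The invariant form $p_2^*\omega-x\,p_1^*\omega$ now vanishes on the $\Qbar$-Zariski closure of $(P_i,a_i)$ in $E^2$. This closure is therefore a translate of an elliptic subcurve of slope $x$. Since $E$ has no complex multiplication, $x\in\Q$. We obtain $a_i=xP_i+c_i$, with $c_i\in E(\Qbar)\otimes\Q$.

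Equation \eqref{eq:rationals} now gives $\{c_1,P_2\}=\{P_1,c_2\}$. Apply an automorphism of $\C/\Qbar$ which sends $(P_1,P_2)$ to $(-P_1,P_2)$. It fixes the left side and negates the right, so both sides are torsion. By Lemma~\ref{lemma:constant}, $c_1=c_2=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:main-4}]
By introducing coordinates for monomials, embed $V$ in $\mathbb A^n_\Q$ as the zero set of equations
$$
q_k(x)=\sum_{0\leq i,j\leq n}c^k_{ij}\,x_ix_j=0,\qquad x_0=1,\quad c^k_{ij}\in\Z .
$$
Let $S=(E^2_\C)^n$. Write its points as $(a^1,\dots,a^n)$, and put $a^0=(P_1,P_2)$. Consider the following families of zero-cycles on $E^2_\C$:
\begin{itemize}
\item[(i)] the differences of the two sides of \eqref{eq:rationals}, for each of $a^1,\dots,a^n$;
\item[(ii)] the cycles $\sum_{i,j}c^k_{ij}\{a^i_1,a^j_2\}$, for each $k$.
\end{itemize}
By Lemma~\ref{lemma:rationals}, the cycles (i) all vanish exactly when $a^i=x_ia^0$ modulo torsion, for some $x\in\Q^n$. In that case, the $k$-th cycle in (ii) is $\{q_k(x)P_1,P_2\}$. This vanishes if and only if $q_k(x)=0$.

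Number all these families $Z^1,\dots,Z^r$, and let $X=(E^2_\C)^r$. Put $Z=\sum_l j_{l*}Z^l$, where $j_l$ is the inclusion of the $l$-th factor. Every $Z_s$ lies in the Albanese kernel. Each $Z^l_s$ has degree zero, so it is recovered from $Z_s$ by the $l$-th projection. Hence $Z_s=0$ if and only if all the $Z^l_s$ vanish. Thus $\Zrat$ is the inverse image in $S(\C)$ of the image of $V(\Q)$ under the injective linear map
$$
\Q^n\to S(\C)\otimes\Q,\qquad x\mapsto(x_1a^0,\dots,x_na^0).\qedhere
$$
\end{proof}

\end{document}
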